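\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3.5cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\left\langle #1 \right\rangle}
\newcommand{\aav}[1]{\big\langle\!\big\langle #1 \big\rangle\!\big\rangle}
\newcommand{\jump}[1]{[\![ #1 ]\!]}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\tr}{{\rm tr}\,}
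\DeclareMathOperator*{\esssup}{ess\,sup}

\title{The incompressible Euler limit of the Boltzmann equation for ill-prepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We derive the incompressible Euler system, with a transported temperature, from the DiPerna--Lions solutions of the hard sphere Boltzmann equation in $\R^3$. The data may generate both sound waves and a kinetic initial layer, and no unproved bound is imposed on the solutions. If $\ep$ is the Mach number and $\ep^{-\alpha}$ the Reynolds number, the result holds for $0<\alpha<1/56$, and for $0<\alpha<1$ when the hydrodynamic part of the data is isentropic. Dispersion of frequency localized acoustic waves compensates for the missing local conservation of energy. The temperature is handled by an algebraic concentration estimate based on Serre's compensated integrability.
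\end{abstract}

\section{Introduction}
\label{i}

A dilute gas behaves like a fluid when its mean free path is short. It behaves like an incompressible fluid when, in addition, its bulk velocity is far below the speed of sound. These effects are measured by the Knudsen and Mach numbers, whose ratio is the inverse of the Reynolds number. The programme of Bardos, Golse and Levermore \cite{BGL} asks for a derivation of the resulting fluid models from the global solutions of DiPerna and Lions \cite{DL}, using only the properties these solutions are known to have. We study the inviscid incompressible regime.

Write the distribution function as $MG$, where $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. The \emph{primitive system} is the Boltzmann equation for hard spheres,
\begin{align}
\label{i1}
\ep\,\partial_t G+v\cdot\Grad G&=\frac{1}{\ep\nu}\,\mathcal{Q}(G),\qquad \nu=\ep^\alpha,\quad x,v\in\R^3,\\
\label{i2}
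\mathcal{Q}(G)&=\int_{\R^3}\int_{S^2}(G'G'_*-GG_*)\,|v-v_*|\,M_*\dd\sigma\dd v_*,
\end{align}
with $G\to1$ as $|x|\to\infty$. Here ${\rm d}\sigma$ is the uniform probability measure on $S^2$, and stars and primes denote evaluation at $v_*$ and at
\[
v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\qquad v'_*=\frac{v+v_*}{2}-\frac{|v-v_*|}{2}\sigma .
\]
The Mach number is $\ep$, the Knudsen number is $\ep^{1+\alpha}$, and $\alpha>0$.

One expects $(G-1)/\ep$ to approach $U\cdot v+\frac12\Theta(|v|^2-5)$, where $U$ and $\Theta$ solve the \emph{target system}
\begin{equation}\label{i3}
\Div U=0,\qquad \partial_tU+U\cdot\Grad U+\Grad P=0,\qquad \partial_t\Theta+U\cdot\Grad\Theta=0 .
\end{equation}

We work with \emph{ill-prepared} data. Set $h(G)=G\log G-G+1$ and $\HH=L^2(M\dd v\dd x)$. For some $g_0\in\HH$, we assume entropic convergence in the sense of \cite{BGL}:
\begin{equation}\label{i4}
\frac{G_{0,\ep}-1}{\ep}\to g_0\ \mbox{in}\ \mathcal{D}'(\R^6),\qquad
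\frac{1}{\ep^2}\iint h(G_{0,\ep})\,M\dd v\dd x\to\frac12\|g_0\|_\HH^2 .
\end{equation}
The function $g_0$ need not be a linearized Maxwellian, and its moments need not satisfy the incompressibility or Boussinesq relations.

The relative entropy method was applied to this limit by Golse \cite{BGP} and by Lions and Masmoudi \cite{LM}, under extra hypotheses on the solutions. Saint-Raymond \cite{SR03} removed those hypotheses for well-prepared data, that is, for $g_0=U_0\cdot v$ with $\Div U_0=0$. In \cite{SR09} she included acoustic waves, temperature fluctuations and the initial layer. The latter result is conditional: it requires a weighted $L^2$ bound in $v$, pointwise in $(t,x)$, which is not known for renormalized solutions; see also \cite[Chapter 5]{SRbook}. The Navier--Stokes limit $\alpha=0$ was proved unconditionally by Golse and Saint-Raymond \cite{GSR1}, \cite{GSR2}, but by compactness arguments that give no information for $\alpha>0$. There is also a separate theory for regular solutions issuing from regular data, see \cite{DEL} and, for ill-prepared data, Bae and Kim \cite{BK}. We know of no earlier unconditional result for renormalized solutions, ill-prepared data, and any $\alpha>0$.

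The obstacle is that a non-constant temperature in the relative entropy calls for the local conservation of energy. Renormalized solutions are only known to satisfy a truncated form of this law. The natural bound for the resulting defect is of order $\nu^{-1/2}$, so it diverges in every inviscid limit.

Our starting point is the treatment of ill-prepared data by Donatelli and Feireisl \cite{DF}, which builds on \cite{Mas} and \cite{FJN}. They put a frequency localized acoustic wave into a relative energy inequality, use its decay in the whole space, and remove the localization only after applying Gronwall's lemma. Dispersive estimates are therefore needed just for a dense set of data. Our acoustic operator has constant coefficients, and we use this freedom to obtain a decay rate strong enough to beat a divergent factor. The argument has three parts.
\begin{itemize}
\item For a dense set of data, the acoustic wave is of order $\sqrt\ep$ in $L^2_tL^\infty_x$. Tested against it, the conservation defect is of order $\sqrt{\ep/\nu}$ up to logarithms.
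\item The temperature $\Theta$ does not disperse, so here the defect itself must be small. A quantitative form of the mixing argument of \cite{GSR0}, \cite{GSR1} gains a power of $\ep$ wherever the density is not too large.
\item Where the density is very large, the gas is either hot or cold. Hot gas is rare, by a pressure estimate deduced from an inequality of Serre \cite{Ser}. Cold gas has too few nearly reversible collisions to contribute to the defect.
\end{itemize}

Section \ref{m} introduces the two classes of solutions and states the main result. Section \ref{r} contains the uniform bounds and the relative entropy. The concentration and pressure estimates are proved in Section \ref{P}, and the acoustic waves are treated in Section \ref{A}. Section \ref{C} combines these ingredients.

\section{Preliminaries, main result}
\label{m}

We write $\av{y}=\int yM\dd v$ and $\|y\|^2=\av{y^2}$. Thus $\|\cdot\|$ always refers to the variable $v$ alone. The symbol $\aav{\cdot}$ denotes the integral with respect to
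\[
{\rm d}\mu=|v-v_*|\,MM_*\dd v\dd v_*\dd\sigma .
\]
This measure is invariant under the exchange of the two particles and under the exchange of $(v,v_*)$ with $(v',v'_*)$. The same is true if $|v-v_*|$ is replaced by any function of it. Let $\Pi$ be the orthogonal projection of $L^2(M\dd v)$ onto the span of $1,v,|v|^2$, and let $\Pi^\perp={\rm Id}-\Pi$. A function $\psi(t,x,v)$ is called \emph{hydrodynamic} if $\Pi\psi=\psi$.

\subsection{Renormalized solutions of the primitive system}

Put
\[
\hh=\av{h(G)},\qquad q=\sqrt{G'G'_*}-\sqrt{GG_*},\qquad D=\aav{q^2}.
\]
A \emph{renormalized solution} is a non-negative $G\in C([0,\infty);L^1_{\rm loc}(\R^6))$ with the following three properties. First,
\begin{equation}\label{m1}
(\ep\partial_t+v\cdot\Grad)\beta(G)=\frac{1}{\ep\nu}\beta'(G)\mathcal{Q}(G)
\end{equation}
in distributions whenever $\beta'\in C_c[0,\infty)$. Second, there is a measure $\mm(t)$ on $\R^3$, with values in the non-negative symmetric matrices, such that
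\begin{equation}\label{m2}
\ep\partial_t\av{G}+\Div\av{vG}=0,\qquad
\ep\partial_t\av{vG}+\Div\big(\av{v\otimes v\,G}+\mm\big)=0 .
\end{equation}
Third, for a.a. $\tau>0$,
\begin{equation}\label{m3}
\int\hh(\tau)\dd x+\frac12\tr\mm(\tau)(\R^3)+\frac{1}{\ep^2\nu}\int_0^\tau\!\!\int D\dd x\dd t\le\int\hh(0)\dd x .
\end{equation}

Such solutions exist globally for all data with $\int\hh(0)\dd x<\infty$. See \cite{DL} and \cite{Lio} for the construction, \cite{LM} for the defect measure $\mm$, and \cite{SR03}, \cite{SRbook} for the present setting. Inequality \eqref{m3} is weaker than the usual entropy inequality, because $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$.

\subsection{Smooth solutions of the target problem}

Write $\Pi g_0=r_0+u_0\cdot v+\frac12\theta_0(|v|^2-3)$, and let $u_0=U_0+\Grad\Phi_0$ be the Helmholtz decomposition. With
\[
\Theta_0=\frac{3\theta_0-2r_0}{5},\qquad p_0=r_0+\theta_0,
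\]
we obtain the orthogonal decomposition in $\HH$
\begin{equation}\label{m4}
\Pi g_0=U_0\cdot v+\Theta_0\frac{|v|^2-5}{2}+\Big(\Grad\Phi_0\cdot v+p_0\frac{|v|^2}{5}\Big).
\end{equation}
The case $\Theta_0=0$ is the isentropic one. We consider solutions of \eqref{i3} in the class
\begin{equation}\label{m5}
U,\Theta\in C([0,T];H^3)\cap C^1([0,T];H^2),\qquad \Grad P\in C([0,T];H^2).
\end{equation}
They exist for some $T>0$ if $U_0,\Theta_0\in H^3(\R^3)$, see Kato \cite{Kat}. The last term in \eqref{m4} generates the acoustic wave
\begin{equation}\label{m6}
\WW_\ep=\Grad\Phi\cdot v+p\frac{|v|^2}{5},\qquad
\ep\partial_tp+\frac53\Delta_x\Phi=0,\quad \ep\partial_t\Grad\Phi+\Grad p=0,
\end{equation}
whose data $p_0,\Grad\Phi_0$ are merely square integrable.

\subsection{Main result}

\begin{Theorem}\label{T}
Let $G_\ep$ be renormalized solutions of \eqref{i1}, \eqref{i2} whose initial values satisfy \eqref{i4}. Suppose that \eqref{i3} has a solution in the class \eqref{m5} with the data $U_0,\Theta_0$. Assume that
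\begin{equation}\label{HYP}
\mbox{either}\quad 0<\alpha<\frac1{56},\qquad\mbox{or}\quad 0<\alpha<1\ \mbox{and}\ \Theta_0=0 .
\end{equation}

Then, as $\ep\to0$,
\begin{equation}\label{m7}
\esssup_{t\in(\ep^2,T)}\Big\|\frac2\ep\big(\sqrt{G_\ep}-1\big)-U\cdot v-\Theta\frac{|v|^2-5}{2}-\WW_\ep\Big\|_\HH\to0 .
\end{equation}
Moreover, for any $t_0\in(0,T)$ and any compact $K\subset\R^3$,
\begin{equation}\label{m8}
\esssup_{t\in(t_0,T)}\int_K\av{(1+|v|^2)\Big|\frac{G_\ep-1}{\ep}-U\cdot v-\Theta\frac{|v|^2-5}{2}\Big|}\dd x\to0 .
\end{equation}
\end{Theorem}

\begin{Remark}
No rate is required in \eqref{i4}, and $T$ is limited only by the life span of the Euler flow. The theorem does not cover every $\alpha>0$: outside \eqref{HYP} we make no claim. The exponent $1/56$ has not been optimized. At $\alpha=1$ the Knudsen number is the square of the Mach number. This is also where the derivations of linear acoustics from renormalized solutions in \cite{GL}, \cite{JLM} stop.
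\end{Remark}

\section{Uniform bounds, relative entropy}
\label{r}

From now on $0<\alpha<1$, $\ep$ is small, and we write $G$ for $G_\ep$. Set
\[
z=\sqrt G-1,\qquad \phi=\frac{2z}{\ep},\qquad n=\av{z^2\one_{G>2}},\qquad \Lambda=|\log\ep|,\qquad \chi=\one_{|v|\le\Lambda}.
\]
Constants $c$ do not depend on $\ep$, and $a\lessapprox b$ means $a\le c\Lambda^cb$. Gaussian integrals over $|v|>\Lambda$ are smaller than any power of $\ep$. The symbol $o(1)$ denotes a quantity that tends to zero with $\ep$, uniformly on $[0,T]$.

\subsection{Entropy and relaxation estimates}

Since $z^2\le h(G)$, relations \eqref{i4} and \eqref{m3} give $\|z\|^2\le\hh$ and
\begin{equation}\label{r1}
\sup_t\int\hh\dd x+\esssup_t\,\tr\mm(\R^3)\le c\ep^2,\qquad \int_0^\infty\!\!\int D\dd x\dd t\le c\ep^4\nu .
\end{equation}
The remaining estimates of this subsection hold pointwise in $(t,x)$. For $L\ge4$,
\begin{equation}\label{r2}
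\av{|v|^2z^2\one_{|v|>L}}\le c\av{h(G)\one_{G>2}}+c\,e^{-L^2/8}\|z\| .
\end{equation}
Indeed, $|v|^2z^2\le8G\log G\le16h(G)$ where $G\ge e^{|v|^2/8}\ge e^2$. Elsewhere $|z|\le e^{|v|^2/16}$, and the Cauchy--Schwarz inequality applies. Taking $L=4$ and $L=\Lambda$ we get
\begin{equation}\label{r3}
\av{(1+|v|^2)G}\le c(1+\hh),\qquad \av{(1+|v|^2)z^2}\lessapprox\hh+\ep^{20}\sqrt\hh .
\end{equation}

Next we use the square root device of \cite{SR03}, \cite{GSR2}. Let $\jump{y}=y'+y'_*-y-y_*$, and define $\tilde\mu$ as $\mu$ with $|v-v_*|$ replaced by $\min\{1,|v-v_*|\}$. The spectral gap inequality for this kernel \cite{BM} reads
\[
\|\Pi^\perp y\|\le c\,\|\jump{y}\|_{L^2(\tilde\mu)} .
\]
We have $\jump{z}=q-(z'z'_*-zz_*)$. For $y=\Pi z$, squaring the identity $y'+y'_*=y+y_*$ gives $\jump{y^2}=-2(y'y'_*-yy_*)$. Also $\|y_1(v)y_2(v_*)\|_{L^2(\tilde\mu)}\le\|y_1\|\,\|y_2\|$. Hence
\begin{align}
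\label{r4}
\|\Pi^\perp z\|&\le c\big(\|z\|^2+\sqrt D\big),\\
\label{r5}
\big\|\Pi^\perp\big(2z-(\Pi z)^2\big)\big\|&\le c\big(\|z\|\,\|\Pi^\perp z\|+\sqrt D\big).
\end{align}
Where $G>2$ we have $z>2/5$, and one of $|\Pi z|$, $|\Pi^\perp z|$ is at least $z/2$. Therefore
\begin{equation}\label{r6}
n\le c\big(\|z\|^4+\|\Pi^\perp z\|^2\big)\le c\big(\|z\|^4+D\big).
\end{equation}
Finally,
\begin{equation}\label{r7}
\av{|v|^2z^2}\le c\big(\hh+\sqrt D\big).
\end{equation}
To see this, apply \eqref{r2} with $L^2=\max\{16,8\log(1/\|z\|)\}$. The region $|v|\le L$ contributes at most $c\|z\|^2+2L^2\|\Pi^\perp z\|^2\le c\|z\|^2+c\|\Pi^\perp z\|$, and \eqref{r4} applies.

\subsection{Fluxes}

Fix $\Gamma\in C^1[0,\infty)$ with $\Gamma(G)=G-1$ for $G\le2$, $0\le\Gamma'\le1$, and $\Gamma'(G)=0$ for $G\ge3$. We abbreviate $\Gamma(G)$ to $\Gamma$. Then
\begin{equation}\label{r8}
|\Gamma-2z-z^2|\le cz^2\one_{G>2},\qquad c^{-1}\min\{z^2,1\}\le\Gamma^2\le c\min\{z^2,1\}.
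\end{equation}
The gas is far from equilibrium on the set
\begin{equation}\label{r9}
\BB=\big\{(t,x)\in(0,T)\times\R^3:\ \|z\|^2>\delta\big\},\qquad \delta=\ep^{9/28}.
\end{equation}
By \eqref{r1}, its time slices satisfy $|\BB_t|\le c\ep^2/\delta$.

We denote by $\mathcal{N}$ any function of $(t,x)$ such that $\ep^{-2}\mathcal{N}\to0$ in $L^1(0,T;L^1+L^2)$. By \eqref{r1}, an example is $\Lambda^c(\sqrt\delta\,\hh+\sqrt D+\ep^{20}\sqrt\hh)$.

\begin{Lemma}\label{Lflux}
Let $\Xi(v)$ be a polynomial of degree at most three with $\Pi\Xi=0$ and $\|\Xi\|\le1$. Then
\begin{equation}\label{r10}
\big|\av{\chi\Gamma\Xi}-2\av{(\Pi z)^2\Xi}\big|\lessapprox\|z\|^2\one_\BB+\mathcal{N}.
\end{equation}
If $\Xi$ has degree two, then, without a logarithmic loss,
\begin{equation}\label{r11}
\big|\av{G\Xi}-2\av{(\Pi z)^2\Xi}\big|\le c\,\hh\one_\BB+c\av{h(G)\one_{G>2}}+\mathcal{N}.
\end{equation}
\end{Lemma}

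\begin{proof}
Replace $\Gamma$ by $2z+z^2$ using \eqref{r8}. Apply \eqref{r5} to the linear term, and $\chi|\Xi|\le c\Lambda^3$ to $z^2-(\Pi z)^2$. The left side of \eqref{r10} is then
\[
\lessapprox\|z\|\,\|\Pi^\perp z\|+n+\sqrt D+\ep^{20}\big(\|z\|+\|z\|^2\big).
\]
The first two terms never exceed $\|z\|^2$. Outside $\BB$ they are at most $c(\sqrt\delta\,\|z\|^2+\sqrt D)$, by \eqref{r4} and the first inequality in \eqref{r6}. This proves \eqref{r10}.

For \eqref{r11}, note that $\av{G\Xi}=\av{(2z+z^2)\Xi}$. On $\BB$ use \eqref{r4} and \eqref{r7}. Outside $\BB$ repeat the argument above, and estimate the additional term $\av{(1-\chi)z^2\Xi}$ by \eqref{r2}.
\end{proof}

Define $r_\ep,u_\ep,\theta_\ep$ by $\Pi\phi=r_\ep+u_\ep\cdot v+\frac12\theta_\ep(|v|^2-3)$. These fields are bounded in $L^\infty(0,T;L^2)$. The components of $A=v\otimes v-\frac13|v|^2\mathbb{I}$ and $B=\frac12v(|v|^2-5)$ lie in the kernel of $\Pi$, and Gaussian integration gives
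\begin{equation}\label{r12}
2\av{(\Pi z)^2A}=\ep^2\Big(u_\ep\otimes u_\ep-\frac13|u_\ep|^2\mathbb{I}\Big),\qquad
2\av{(\Pi z)^2B}=\frac52\ep^2\theta_\ep u_\ep .
\end{equation}

\subsection{Conservation defects}

A hydrodynamic function $\psi$, which may depend on $\ep$, is called \emph{bounded} if $\|\psi\|$ is bounded in $L^\infty(0,T;L^2\cap L^\infty(\R^3))$ uniformly in $\ep$. For such functions, \eqref{r1} and \eqref{r8} imply
\begin{equation}\label{r13}
\frac1\ep\int\av{\chi\Gamma\psi}\dd x=(\phi,\psi)_\HH+o(1).
\end{equation}
The defect in the truncated conservation laws is governed by
\begin{equation}\label{r14}
I=\aav{GG_*\,\one_{G\le3}\,\one_{GG_*\le4G'G'_*}},\qquad J=(I-\ep^{20})^+ .
\end{equation}

\begin{Lemma}\label{Ldef}
We have
\begin{equation}\label{r15}
J\lessapprox\sqrt{n\hh}\le\hh .
\end{equation}
If $\psi$ is hydrodynamic and bounded, with coefficients in $C([0,T];H^3)\cap C^1([0,T];H^2)$, then for $\tau\le T$
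\begin{equation}\label{r16}
\begin{split}
\Big|\big[(\phi,\psi)_\HH\big]_{t=0}^{t=\tau}&-\frac1{\ep^2}\int_0^\tau\!\!\int\av{\chi\Gamma\,(\ep\partial_t+v\cdot\Grad)\psi}\dd x\dd t\Big|\\
&\le\frac{c\Lambda^c}{\ep\sqrt\nu}\Big(\int_0^T\!\!\int\|\psi\|^2J\dd x\dd t\Big)^{1/2}+o(1).
\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
Let $\mathcal{G}$ be the set of collisions with $G,G_*,G',G'_*\le2$ and $|v|^2+|v_*|^2\le\Lambda^2$. It is invariant under the symmetries of $\mu$. On $\mathcal{G}$ we have $\chi\Gamma'(G)=1$, and $\jump{\psi}=0$ everywhere. Hence $\mathcal{G}$ contributes nothing to
\[
\mathcal{C}=\aav{\chi\Gamma'(G)\psi\,(G'G'_*-GG_*)} .
\]
\emph{Accordingly, the integral defining $I$ in \eqref{r14} is taken over the complement $\mathcal{G}^c$ only, here and in the rest of the paper.}

We have
\begin{equation}\label{r17}
G'G'_*-GG_*=q^2+2q\sqrt{GG_*},
\end{equation}
and $\sqrt{GG_*}\le2|q|$ whenever $GG_*>4G'G'_*$. It follows that
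\[
|\mathcal{C}|\lessapprox\|\psi\|\big(D+\sqrt{DI}\big).
\]
Now test \eqref{m1}, with $\beta=\Gamma$, against $\ep^{-2}\chi\psi M$. This is justified by a cut-off in $x$, since $\Gamma\in L^\infty(0,T;\HH)$ and the collision term is integrable by \eqref{r1}, \eqref{r3}, \eqref{r17}. The collision term is $\ep^{-3}\nu^{-1}\iint\mathcal{C}$. Thus \eqref{r16} follows from \eqref{r1}, \eqref{r13} and $I\le J+\ep^{20}$.

Separating $G_*\le2$ from $G_*>2$ and using the symmetries of $\mu$, we find
\[
I\le6\mu(\mathcal{G}^c)+3\aav{G_*\one_{G_*>2}}\le c\av{(1+|v|)z^2\one_{G>2}}+\ep^{40}.
\]
By \eqref{r3} and $n\le\hh$, the last average is $\lessapprox\sqrt{n(\hh+\ep^{40})}\le2\sqrt{n\hh}+\ep^{40}$. This gives \eqref{r15}.
\end{proof}

\subsection{The initial layer}

The entropy carried by $\Pi^\perp g_0$ is dissipated almost instantly. The proof is a variant of the linearized limit of Levermore \cite{Lev}.

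\begin{Lemma}\label{Llayer}
For a.a. $\tau>\ep^2$,
\begin{equation}\label{r18}
\frac1{\ep^2}\Big(\int\hh(\tau)\dd x+\frac12\tr\mm(\tau)(\R^3)\Big)\le\frac12\|\Pi g_0\|_\HH^2+o(1).
\end{equation}
\end{Lemma}

\begin{proof}
Use the time $s=t/(\ep^2\nu)$ and put $\hat q=2q/\ep$. By \eqref{r1}, along a subsequence, $\phi\to g$ weakly-$*$ in $L^\infty(0,\infty;\HH)$ and $\hat q$ converges weakly in $L^2({\rm d}s\dd x\dd\mu)$. Since $\hat q=\jump{\phi}+\frac\ep2(\phi'\phi'_*-\phi\phi_*)$, its limit is $\jump{g}$. Equations \eqref{m1} and \eqref{r17} give
\[
(\partial_s+\ep\nu\,v\cdot\Grad)\frac\Gamma\ep=\iint\Gamma'(G)\Big(\sqrt{GG_*}\,\hat q+\frac\ep4\hat q^2\Big)|v-v_*|M_*\dd\sigma\dd v_* .
\]
Both $\Gamma/\ep$ and $(G-1)/\ep$ differ from $\phi$ by at most $c\ep\phi^2$. In particular, $\phi(0)\to g_0$ weakly in $\HH$. Moreover, $|\Gamma'(G)\sqrt{GG_*}-1|\le c(|z|+|z_*|)$, which by \eqref{r3} tends to zero in $L^2_{\rm loc}({\rm d}s\dd x;L^2(\mu))$.

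Consequently $\partial_sg+\mathcal{L}g=0$ and $g(0)=g_0$, where $\mathcal{L}$ is the linearized collision operator, $\av{g\mathcal{L}g}=\frac14\aav{\jump{g}^2}$. This operator is self-adjoint, its kernel is the range of $\Pi$, and it is a bounded perturbation of a positive multiplier \cite{CIP}. Hence $g=e^{-s\mathcal{L}}g_0$, which tends to $\Pi g_0$ as $s\to\infty$. By weak lower semicontinuity,
\[
\liminf_{\ep\to0}\frac1{\ep^4\nu}\int_0^{\ep^2}\!\!\!\int D\dd x\dd t
=\liminf_{\ep\to0}\frac14\int_0^{1/\nu}\!\!\!\int\aav{\hat q^2}\dd x\dd s
\ge\frac12\|\Pi^\perp g_0\|_\HH^2 .
\]
Combine this with \eqref{m3} and \eqref{i4}.
\end{proof}

\subsection{Relative entropy}

In analogy with \cite{DF}, split a function $y$ into $[y]_{\rm ess}=y\one_{|z|\le\sqrt\ep}$ and $[y]_{\rm res}=y-[y]_{\rm ess}$. For a bounded hydrodynamic $\psi$, define
\[
\EE=\frac12\big\|[\phi]_{\rm ess}-\psi\big\|_\HH^2+\frac1{\ep^2}\int\av{[h(G)]_{\rm res}}\dd x+\frac1{2\ep^2}\tr\mm(\R^3).
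\]
We have $h(G)=2z^2+O(|z|^3)$ for small $z$. Also $|[\phi]_{\rm res}|\le2\ep^{-3/2}z^2$, so splitting at $|v|=\Lambda$ gives $([\phi]_{\rm res},\psi)_\HH=o(1)$. Expanding the square and using Lemma \ref{Llayer}, we obtain the \emph{relative entropy inequality}
\begin{equation}\label{r19}
\EE(\tau)\le\frac12\|\Pi g_0\|_\HH^2-(\phi,\psi)_\HH(\tau)+\frac12\|\psi(\tau)\|_\HH^2+o(1)
\quad\mbox{for a.a.}\ \tau\in(\ep^2,T).
\end{equation}
Since $z^2\le h(G)$ and $|\BB_t|=o(1)$, we also have
\begin{equation}\label{r20}
\|\phi-\psi\|_\HH^2+\frac1{\ep^2}\int\Big(\hh\one_\BB+\av{h(G)\one_{G>2}}\Big)\dd x+\frac1{\ep^2}|\mm|(\R^3)\le c\,\EE+o(1),
\end{equation}
where $c$ does not depend on $\psi$.

\section{Concentration and pressure estimates}
\label{P}

This section is needed only if $\Theta_0\ne0$, and we assume $\alpha<1/56$ throughout. Put $W=\av{\Gamma^2}$ and
\[
\BB_1=\BB\cap\{W\le c_0\},\qquad \BB_2=\BB\cap\{W>c_0\},
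\]
where $c_0$ is the absolute constant of Lemma \ref{Lamb} below.

\begin{Proposition}\label{Pconc}
We have
\begin{align}
\label{P1}
\int_{\BB_1}\|z\|^2\dd x\dd t+|\BB_2|&\lessapprox\ep^2\delta,\\
\label{P2}
\int_0^T\!\!\int J\dd x\dd t&\lessapprox\ep^{2+1/56}.
\end{align}
\end{Proposition}

\subsection{Mixing by free transport}

\begin{Lemma}\label{Lmix}
We have $\int_\BB W\dd x\dd t\lessapprox\ep^2\delta$.
\end{Lemma}

\begin{proof}
The function $w=\chi\Gamma^2$ solves $(\ep\partial_t+v\cdot\Grad)w=S$, with $S=2(\ep\nu)^{-1}\chi\Gamma\,\Gamma'(G)\mathcal{Q}(G)$. By \eqref{r3} and \eqref{r8}, $\aav{wG_*}\lessapprox W(1+\hh)\le c\hh$. Hence \eqref{r17} and \eqref{r1} yield
\[
\int_0^T\!\!\int\av{|S|}\dd x\dd t\lessapprox\frac1{\ep\nu}\int_0^T\!\!\int\big(D+\sqrt{D\hh}\big)\dd x\dd t\le\frac{c\ep^2}{\sqrt\nu}.
\]
Let $s=\delta\sqrt\nu$. For $t>\ep s$, integration along characteristics gives
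\[
w(t,x,v)\le w(t-\ep s,x-sv,v)+\int_0^s|S|(t-\ep r,x-rv,v)\dd r .
\]
Integrate over $\BB\times\R^3$ with weight $M$. The times $t\le\ep s$ contribute at most $c\ep^3s$, so
\begin{equation}\label{P3}
\int_\BB\av{w}\dd x\dd t\lessapprox\ep^2\delta+\int_0^T\!\!\int\av{w\one_{V(t,x)}}\dd x\dd t,
\end{equation}
where $V(t,x)=\{v:(t+\ep s,x+sv)\in\BB\}$. Since $\ep^2\nu^{-3/2}\le\delta^6$,
\[
|V(t,x)|\le\frac{c\ep^2}{\delta s^3}\le c\delta^2 .
\]
On $\BB$ we get $\av{w\one_V}\le c\delta^2\le c\delta\|z\|^2$. Outside $\BB$ we use $w\le cz^2$, the bound $(\Pi z)^2M\le c\|z\|^2$, and \eqref{r4}:
\[
\av{w\one_V}\le c\big(\delta^2\|z\|^2+\|z\|^4+D\big)\le c\big(\delta\|z\|^2+D\big).
\]
Thus the right side of \eqref{P3} is at most $c\ep^2\delta$. Finally, $W\le\av{w}+\ep^{20}$ and $|\BB|\le c$.
\end{proof}

\subsection{Large values in the presence of ambient gas}

The quantity $W$ does not measure how large $G$ is. When $W$ is small, however, most velocities are populated as in equilibrium, and collisions with them dissipate the large values.

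\begin{Lemma}\label{Lamb}
There is $c_0>0$ such that, at any point where $W\le c_0$,
\[
\|z\|^2\le c\Big(W+\frac D\ep+\ep^2(1+\hh)\Big).
\]
\end{Lemma}

\begin{proof}
Let $B_r$ be the ball of radius $r$ about the origin, and $\mathcal{O}=\{v:\frac12\le G\le2\}$. Then $|B_r\setminus\mathcal{O}|\le c(r)W$. If $G>64$ and $v_*,v'_*\in\mathcal{O}$, the inequality $GG_*\le2q^2+2G'G'_*$ gives $G\le4q^2+8G'$. Therefore
\begin{equation}\label{P4}
G\le8q^2+8G'\one_{G'>4}.
\end{equation}
We integrate \eqref{P4} with respect to $|v-v_*|\dd\mu$, using two geometric facts. First, for fixed $v,v_*$, the variable $|v'_*-v_*|^2$ is uniformly distributed on $[0,|v-v_*|^2]$. Second, for any measurable $Z\subset\R^3$, Carleman's change of variables gives
\begin{equation}\label{P5}
\begin{split}
\int_{B_1}\!\int\one_Z(v'_*)|v-v_*|^2\dd\sigma\dd v_*
&=\frac1\pi\int_Z\frac{1}{|v-y|}\int_{B_1\cap(y+(v-y)^\perp)}\!\!|v-v_*|\dd\mathcal{H}^2(v_*)\dd y\\
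&\le(1+|v|)\int_Z\frac{{\rm d}y}{|v-y|}.
\end{split}
\end{equation}
The same bound holds with $v'$ in place of $v'_*$. Let $m_1=\min_{B_1}M$, and fix $r\ge2$ so large that $64\av{\one_{|v|\ge r-1}}\le m_1$.

Suppose first that $|v|\le10r$ and $v_*\in B_1$. Then $v',v'_*\in B_{10r+1}$. By \eqref{P5}, if $c_0$ is small, the pairs $(v_*,\sigma)$ with $v_*,v',v'_*\in\mathcal{O}$ have $|v-v_*|^2\dd\sigma\dd v_*$-measure bounded below, uniformly in $v$. For these pairs the last term of \eqref{P4} vanishes. Hence
\[
\av{G\one_{G>64}\one_{|v|\le10r}}\le cD .
\]

Suppose next that $10r<|v|\le1/\ep$. The pairs with $v_*\in B_1$ and $r\le|v'_*-v_*|\le2r$ have measure $3r^2|B_1|$. Those with $v_*\notin\mathcal{O}$ have measure $3r^2|B_1\setminus\mathcal{O}|$. By \eqref{P5}, those with $v'_*\notin\mathcal{O}$ have measure at most $2|B_{2r+1}\setminus\mathcal{O}|$. For small $c_0$, a set of measure at least $r^2$ remains, and we integrate \eqref{P4} over it. On this set $|v'_*|\ge r-1$. Exchanging primed and unprimed velocities in the last term, we obtain
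\[
m_1r^2\av{G\one_{G>64}\one_{10r<|v|\le1/\ep}}\le\frac{16}{\ep}D+32r^2\av{\one_{|v|\ge r-1}}\av{G\one_{G>4}} .
\]

By \eqref{r3}, the region $|v|>1/\ep$ carries mass at most $c\ep^2(1+\hh)$. Adding the three estimates gives
\[
\av{G\one_{G>64}}\le\frac c\ep D+c\ep^2(1+\hh)+\frac12\av{G\one_{G>4}} .
\]
The lemma follows, because $\av{G\one_{4<G\le64}}+\av{z^2\one_{G\le64}}\le cW$.
\end{proof}

Lemmas \ref{Lmix} and \ref{Lamb}, together with \eqref{r1} and $|\BB|\le c\ep^2/\delta$, prove \eqref{P1}.

\subsection{Pressure estimates}

The set $\BB_2$ is small, but it may contain very dense gas, whose mass is controlled by the entropy with a logarithmic gain only. As in \cite{DF}, we need a pressure estimate for the residual part. Let
\[
\vr=\av{G},\qquad \mathbb{T}=\av{(1,v)\otimes(1,v)\,G},\qquad F=(\det\mathbb{T})^{1/3}.
\]
For a Maxwellian, $F$ is $\vr^{1/3}$ times the pressure. We use Serre's inequality \cite{Ser}: if $\mathbb{S}$ is a smooth, compactly supported field of non-negative symmetric $4\times4$ matrices on $\R^4$, then
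\begin{equation}\label{P6}
\int(\det\mathbb{S})^{1/3}\dd y\le c\Big(\int|{\rm div}_y\mathbb{S}|\dd y\Big)^{4/3}.
\end{equation}
Serre applied it to gases of finite mass. A covering argument of Gehring type allows us to discard the background.

\begin{Lemma}\label{Lpress}
There is an absolute constant $\lambda$ such that
\[
\int_\ep^T\!\!\int F\one_{F>2\lambda}\dd x\dd t\le c\ep^2 .
\]
\end{Lemma}

\begin{proof}
Use the variables $y=(y_0,x)=(t/\ep,x)$. Add $\mm$ to the lower right $3\times3$ block of $\mathbb{T}$. By \eqref{m2}, the resulting non-negative matrix measure is divergence free in $\{y_0>0\}$. By \eqref{r3}, its trace is at most $c({\rm d}y+\mathfrak{e})$, where $\mathfrak{e}=(\hh\dd x+\tr\mm)\dd y_0$. Multiply this matrix by a cut-off function, mollify, and apply \eqref{P6} and Fatou's lemma. For concentric balls with $B_{2r}\subset\{y_0>0\}$, this gives
\[
\frac1{|B_r|}\int_{B_r}F\dd y\le c_1\Big(1+\frac{\mathfrak{e}(B_{2r})}{|B_{2r}|}\Big)^{4/3}.
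\]
Put $\lambda=2^{4/3}c_1$. Whenever the mean of $F$ over $B_r$ exceeds $\lambda$, we have $\mathfrak{e}(B_{2r})>|B_{2r}|$.

Let $y$ be a Lebesgue point of $F$ with $F(y)>2\lambda$ and $1<y_0<T/\ep$. Let $r=r(y)$ be the largest radius not exceeding $1/2$ for which the mean of $F$ over $B_r(y)$ is at least $2\lambda$. By \eqref{r1},
\[
|B_{2r}|<\mathfrak{e}(B_{2r}(y))\le c\ep^2r .
\]
Hence $10r\le1/2$, and the mean of $F$ over $B_{10r}(y)$ is less than $2\lambda$. By Vitali's lemma, there are disjoint balls $B_{2r_i}(y_i)$ such that the balls $B_{10r_i}(y_i)$ cover all these points. Consequently,
\[
\int_{1<y_0<T/\ep}F\one_{F>2\lambda}\dd y\le c\sum_i|B_{2r_i}|\le c\,\mathfrak{e}\big(\{0<y_0<T/\ep+1\}\big)\le c\ep .
\]
Returning to the variable $t$ multiplies this bound by $\ep$.
\end{proof}

\subsection{Collisions in a dense gas}

\begin{Lemma}\label{Ldense}
At any point where $\vr\ge2^{12}$,
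\[
I\le c\,\vr^{-1/16}\big(\tr\mathbb{T}+F+D\big).
\]
\end{Lemma}

\begin{proof}
We always have $I\le c\av{(1+|v|)G}\le c\sqrt{\vr\,\tr\mathbb{T}}$. This proves the claim if $F+D\ge\vr^{9/8}$, so assume $F+D<\vr^{9/8}$.

Let $\bar u=\av{vG}/\vr$ and $\mathbb{P}=\av{(v-\bar u)\otimes(v-\bar u)G}$. Since $\det\mathbb{T}=\vr\det\mathbb{P}$, the smallest eigenvalue of $\mathbb{P}$ is at most $F\vr^{-1/3}\le\vr^{19/24}$. Let ${\bf e}$ be a corresponding unit eigenvector, and set
\[
\eta(v)=|{\bf e}\cdot(v-\bar u)|,\qquad a(l)=\frac1\vr\av{G\one_{\eta>l}},\qquad \ell=\vr^{-1/16}.
\]
Chebyshev's inequality gives $a(\ell)\le\vr^{-1/12}\le\frac12$. Thus most of the mass lies in a thin slab. We improve this bound by means of the dissipation.

For fixed $v,v_*$, each of ${\bf e}\cdot v'$ and ${\bf e}\cdot v'_*$ is uniformly distributed on an interval of length $|v-v_*|$. Hence
\begin{equation}\label{P7}
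\int\one_{\min\{\eta',\eta'_*\}\le l}\dd\sigma\le\frac{4l}{|v-v_*|}.
\end{equation}
Let $l\ge\ell$. If $\eta>9l$ and $\eta_*\le l$, then $|v-v_*|\ge8l$, so $\eta',\eta'_*>l$ with probability at least $\frac12$. Integrate $GG_*\le2G'G'_*+2q^2$ over these collisions with respect to $MM_*\dd v\dd v_*\dd\sigma$:
\[
\frac12\vr^2a(9l)\big(1-a(l)\big)\le2\vr^2a(l)^2+\frac D{4l}.
\]
It follows that $a(9l)\le8a(l)^2+\vr^{-13/16}$. Three iterations yield
\[
a(9^3\ell)\le c\vr^{-2/3}.
\]

Now divide the collisions in $I$ into three classes. Those with $|v-v_*|>\vr^{1/16}$ contribute at most $c\vr^{-1/16}\tr\mathbb{T}$, since $G\le3$. Those with $\min\{\eta',\eta'_*\}\le9^3\ell$ contribute at most $c\ell\vr$, by \eqref{P7}. For the others we use $GG_*\le4G'G'_*$, which bounds their contribution by
\[
4\vr^{1/16}\big(\vr\,a(9^3\ell)\big)^2\le c\vr^{1/16+2/3}\le c\vr^{15/16}.
\]
As $\vr\le\tr\mathbb{T}$, the lemma is proved.
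\end{proof}

\subsection{Concentration estimates - conclusion}

We prove \eqref{P2}. Let $R=\ep^{-2/7}$, so that $\sqrt{R\delta}=R^{-1/16}=\ep^{1/56}$. All integrals below are restricted to $0<t<T$.

Consider first the set $\{\vr\le R\}$. Outside $\BB$, \eqref{r6} gives $n\le c(\delta\hh+D)$. On $\BB_1$ we have $n\le\|z\|^2$, and on $\BB_2$ we have $n\le\vr\le R$. Thus \eqref{P1} gives $\int_{\{\vr\le R\}}n\lessapprox\ep^2R\delta$. By \eqref{r15} and the Cauchy--Schwarz inequality,
\[
\int_{\{\vr\le R\}}J\dd x\dd t\lessapprox\ep^2\sqrt{R\delta}.
\]

On $\{\vr>R\}$, Jensen's inequality gives $\hh\ge h(\vr)\ge1$. There, by \eqref{r3},
\[
\tr\mathbb{T}+F\le c\hh+F\one_{F>2\lambda}.
\]
We use Lemmas \ref{Lpress} and \ref{Ldense} for $t>\ep$, and \eqref{r15} for $t\le\ep$, to obtain
\[
\int_{\{\vr>R\}}J\dd x\dd t\lessapprox\ep^2R^{-1/16}+\ep^3 .
\]
This completes the proof of Proposition \ref{Pconc}.

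We also record a consequence for the heat flux:
\begin{equation}\label{P8}
\Big|\av{\chi\Gamma B}-\frac52\ep^2\theta_\ep u_\ep\Big|\le c\,\hh\one_\BB+\mathcal{N}.
\end{equation}
Outside $\BB_2$ this follows from \eqref{r10}, \eqref{r12} and \eqref{P1}. On $\BB_2$ the left side is at most $c+c\hh$, and $\one_{\BB_2}$ is of type $\mathcal{N}$ by \eqref{P1}.

\section{Acoustic waves}
\label{A}

We return to the range $0<\alpha<1$. Following \cite{DF}, we cut off the low and high frequencies of the acoustic data. Choose real functions $p_0^k,\Phi_0^k$ with Fourier transforms in $C_c^\infty(\R^3\setminus\{0\})$ such that
\[
p_0^k\to p_0,\qquad \Grad\Phi_0^k\to\Grad\Phi_0\qquad\mbox{in}\ L^2(\R^3)\ \mbox{as}\ k\to\infty .
\]
Let $\WW_\ep^k$ be the corresponding solution of \eqref{m6}. That system conserves the quantity $\|\WW_\ep\|_\HH^2=\int(|\Grad\Phi|^2+\frac35p^2)\dd x$. Hence
\begin{equation}\label{A1}
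\omega_k=\|\WW_\ep^k(t)-\WW_\ep(t)\|_\HH
\end{equation}
is independent of $t$ and $\ep$, and $\omega_k\to0$ as $k\to\infty$. For fixed $k$, conservation of Sobolev norms and the decay of three-dimensional waves give
\begin{equation}\label{A2}
\|\WW_\ep^k\|_\HH+\|\Grad\WW_\ep^k\|_\HH\le c_k,\qquad
\sup_x\big(\|\WW_\ep^k\|+\|\Grad\WW_\ep^k\|\big)\le\frac{c_k}{1+t/\ep}.
\end{equation}
The last function has norm at most $c_k\ep\Lambda$ in $L^1(0,T)$ and at most $c_k\sqrt\ep$ in $L^2(0,T)$. The second bound corresponds to the forbidden endpoint of the Strichartz estimates. It is available because $c_k$ may depend on the chosen datum.

\begin{Proposition}\label{Pac}
For every fixed $k$,
\begin{equation}\label{A3}
\big[(\phi,\WW_\ep^k)_\HH\big]_{t=0}^{t=\tau}=o(1).
\end{equation}
\end{Proposition}

\begin{proof}
Apply Lemma \ref{Ldef} with $\psi=\WW_\ep^k$. System \eqref{m6} says exactly that $\ep\partial_t\psi+\Pi(v\cdot\Grad\psi)=0$. Thus
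\[
(\ep\partial_t+v\cdot\Grad)\psi=\Pi^\perp(v\cdot\Grad\psi),
\]
and Lemma \ref{Lflux} applies. By \eqref{r10}, \eqref{r1} and \eqref{A2}, the flux integral in \eqref{r16} is bounded by
\[
\frac1{\ep^2}\int_0^T\!\!\int\|\Grad\psi\|\big(c\Lambda^c\hh+\mathcal{N}\big)\dd x\dd t\le c_k\Lambda^c\ep+o(1).
\]
For the defect, the crude bound $J\lessapprox\hh$ suffices:
\[
\frac1{\ep\sqrt\nu}\Big(\int_0^T\!\!\int\|\psi\|^2J\dd x\dd t\Big)^{1/2}
\lessapprox\frac1{\sqrt\nu}\Big(\int_0^T\sup_x\|\psi\|^2\dd t\Big)^{1/2}\le c_k\,\ep^{(1-\alpha)/2}.
\]
Since $\alpha<1$, this power of $\ep$ absorbs all logarithms.
\end{proof}

\section{Conclusion, proof of the main result}
\label{C}

\subsection{Relative entropy ansatz}

Fix $k$ and take in \eqref{r19}
\[
\psi=\psi_U+\psi_\Theta+\WW_\ep^k,\qquad \psi_U=U\cdot v,\qquad \psi_\Theta=\Theta\frac{|v|^2-5}{2}.
\]
The three terms are orthogonal in $\HH$, and the norm of each is constant in time. Since $\phi(0)\to g_0$ weakly in $\HH$, relations \eqref{r19}, \eqref{m4} and \eqref{A3} give
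\begin{equation}\label{C1}
\EE(\tau)\le\frac12\omega_k^2-\big[(\phi,\psi_U+\psi_\Theta)_\HH\big]_{t=0}^{t=\tau}+o(1)
\quad\mbox{for a.a.}\ \tau\in(\ep^2,T).
\end{equation}
Call a function of $\tau$ \emph{admissible} if its modulus is at most $c\int_0^\tau\EE\dd t+o(1)$, with $c$ independent of $k$. The term $o(1)$ may depend on $k$. We show that the bracket in \eqref{C1} is admissible.

\subsubsection{Step 1 - linear and quadratic remainders}

By \eqref{r3}, the moments of $(G-1)/\ep=\phi+z^2/\ep$ of order at most two differ from those of $\phi$ by terms vanishing in $L^\infty(0,T;L^1+L^2)$. Put $p_\ep=r_\ep+\theta_\ep$. By \eqref{r4},
\[
\av{v\otimes v\,\phi}-p_\ep\mathbb{I}\to0\quad\mbox{in}\ L^2(0,T;L^1+L^2).
\]
Divide \eqref{m2} by $\ep$ and let $\ep\to0$. Every weak limit of $u_\ep$ is solenoidal. Every weak limit of $p_\ep$ has zero gradient and lies in $L^\infty(0,T;L^2)$, so it vanishes. Consequently, for fixed $\Grad\zeta_1,\zeta_2\in L^\infty(0,T;L^2)$,
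\begin{equation}\label{C2}
\int_0^\tau\!\!\int\big(u_\ep\cdot\Grad\zeta_1+p_\ep\zeta_2\big)\dd x\dd t=o(1).
\end{equation}
The convergence is uniform because these integrals are uniformly Lipschitz in $\tau$.

Next, $|u_\ep-U|^2+|\theta_\ep-\Theta|^2\le c\|\phi-\psi\|^2+c\|\WW_\ep^k\|^2$. The gradients of $U$ and $\Theta$ are bounded in $L^2\cap L^\infty$. Using \eqref{r20} for the first term and \eqref{A2} for the second, we see that
\begin{equation}\label{C3}
\int_0^\tau\!\!\int\big(|u_\ep-U|^2+|\theta_\ep-\Theta|^2\big)\big(|\Grad U|+|\Grad\Theta|\big)\dd x\dd t
\quad\mbox{is admissible.}
\end{equation}

\subsubsection{Step 2 - the velocity term}

Test the momentum equation in \eqref{m2} with $U/\ep^2$. This is allowed because $\av{vG}$ and $\av{v\otimes v\,G}-\mathbb{I}$ belong to $L^\infty(0,T;L^1+L^2)$. Since $\Div U=0$,
\[
\big[(\phi,\psi_U)_\HH\big]_{t=0}^{t=\tau}=\int_0^\tau\!\!\int\Big(u_\ep\cdot\partial_tU+\frac{\av{AG}}{\ep^2}:\Grad U\Big)\dd x\dd t
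+\frac1{\ep^2}\int_0^\tau\!\!\int\Grad U:{\rm d}\mm\dd t+o(1).
\]
By \eqref{r20}, the term with $\mm$ is admissible. By \eqref{r11}, \eqref{r12} and \eqref{r20}, replacing $\av{AG}/\ep^2$ by $u_\ep\otimes u_\ep$ produces an admissible error. In view of \eqref{i3}, what remains is
\[
\int_0^\tau\!\!\int\Big[(u_\ep-U)\otimes(u_\ep-U):\Grad U+u_\ep\cdot\Grad\Big(\frac12|U|^2-P\Big)\Big]\dd x\dd t .
\]
This is admissible by \eqref{C2} and \eqref{C3}.

\subsubsection{Step 3 - the temperature term}

If $\Theta_0=0$, then $\psi_\Theta=0$. Otherwise $\alpha<1/56$, and we apply Lemma \ref{Ldef} to $\psi_\Theta$. By \eqref{P2}, the right side of \eqref{r16} is at most
\[
c\Lambda^c\ep^{(1/56-\alpha)/2}+o(1)=o(1).
\]
Moreover,
\[
(\ep\partial_t+v\cdot\Grad)\psi_\Theta=\ep\partial_t\psi_\Theta+B\cdot\Grad\Theta,\qquad
\av{\phi\,\frac{|v|^2-5}{2}}=\frac52\theta_\ep-p_\ep .
\]
We use \eqref{r13} for the time derivative, and \eqref{P8} with \eqref{r20} for the heat flux. Up to an admissible error, $[(\phi,\psi_\Theta)_\HH]_{t=0}^{t=\tau}$ equals
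\[
\begin{split}
&\int_0^\tau\!\!\int\Big[\Big(\frac52\theta_\ep-p_\ep\Big)\partial_t\Theta+\frac52\theta_\ep u_\ep\cdot\Grad\Theta\Big]\dd x\dd t\\
&\quad=\int_0^\tau\!\!\int\Big[\frac52(\theta_\ep-\Theta)(u_\ep-U)\cdot\Grad\Theta+\frac54u_\ep\cdot\Grad\Theta^2+p_\ep\,U\cdot\Grad\Theta\Big]\dd x\dd t .
\end{split}
\]
Again this is admissible by \eqref{C2} and \eqref{C3}.

\subsubsection{Step 4 - conclusion}

The functional $\EE$ is bounded, so the interval $(0,\ep^2)$ contributes $o(1)$ to its time integral. Inequality \eqref{C1} becomes
\[
\EE(\tau)\le\frac12\omega_k^2+c\int_{\ep^2}^\tau\EE\dd t+o(1)\quad\mbox{for a.a.}\ \tau\in(\ep^2,T),
\]
with $c$ independent of $k$. Gronwall's lemma, \eqref{r20} and \eqref{A1} yield
\[
\limsup_{\ep\to0}\ \esssup_{t\in(\ep^2,T)}\|\phi-\psi_U-\psi_\Theta-\WW_\ep\|_\HH\le c\,\omega_k .
\]
Letting $k\to\infty$ proves \eqref{m7}.

By \eqref{A1} and \eqref{A2}, $\int_K\|\WW_\ep\|^2\dd x\to0$ uniformly on $[t_0,T]$. By \eqref{r3}, $\ep^{-1}\int_K\av{(1+|v|^2)z^2}\dd x\to0$ uniformly on $[0,T]$. Since $(G-1)/\ep=\phi+z^2/\ep$, assertion \eqref{m8} follows from \eqref{m7}. Theorem \ref{T} is proved.

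\end{document}
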